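# The Liouville theorem at every energy for generic periodic elliptic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuchment and Pinchover reduced the Liouville problem for a periodic elliptic operator to hypotheses on its dispersion relation. For self-adjoint second order operators we remove these hypotheses for almost every potential, with the metric and magnetic potential arbitrary and fixed. The space of solutions of growth order $N$ is trivial off the spectrum and infinite dimensional in the interior of the spectrum. At every spectral edge its dimension is that of the harmonic polynomials of degree at most $N$, doubled only when time reversal forces this. In particular we prove the Kuchment–Pinchover conjecture on gap edges, including its uniqueness assertion. We also prove that, generically, all band crossings are transversal and all critical points of simple bands are nondegenerate. It suffices to perturb the potential in an arbitrarily small ball.

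## 1. Introduction

### 1.1. Setting

Let $M$ be a closed connected Riemannian manifold with $\dim M\ge2$ and a smooth positive density $\mu$. Let $X\to M$ be a connected normal covering with deck group $\mathbb Z^n$, $n\ge2$. Fix a smooth real one-form $A$ on $M$ and put $B=dA$. For $V\in C^\infty:=C^\infty(M,\mathbb R)$ consider on $X$ the operator
$$H_V=(d+iA)^*(d+iA)+V,$$
with the adjoint taken using $\mu$. Every smooth periodic formally self-adjoint scalar second order operator on $\mathbb R^n$ with positive definite principal symbol has this form.

Choose a smooth $\varphi:X\to\mathbb R^n$ with $\varphi(gx)=\varphi(x)+g$ for $g\in\mathbb Z^n$. The operator $H_V(k)=e^{-ik\cdot\varphi}H_Ve^{ik\cdot\varphi}$ acts on $M$. Its eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\cdots$ are continuous functions on $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$, and the union of their ranges is the spectrum $\sigma(H_V)$. An *edge* is a boundary point of $\sigma(H_V)$. The real Fermi surface is
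$$F_E=\{k\in\mathbb T^n: E\in\sigma(H_V(k))\}.$$

For an integer $N\ge0$, let $d_N(E)$ be the dimension of the space of solutions of $H_Vu=Eu$ with $|u|\le C(1+|\varphi|)^N$. Let
$$h_{n,N}=\binom{n+N}{n}-\binom{n+N-2}{n}$$
be the dimension of the space of harmonic polynomials of degree at most $N$ on $\mathbb R^n$.

### 1.2. Known results

Extending work of Avellaneda–Lin and Moser–Struwe, Kuchment and Pinchover proved the following. See [KP1, Theorem 23 and Corollary 11] for $\mathbb R^n$ and [KP2, Section 4] for coverings.

**Theorem KP.** *If $F_E$ is empty, then $d_N(E)=0$. If $F_E$ is infinite, then $d_N(E)=\infty$. Suppose $F_E$ is finite and that, at each of its points, $E$ is a simple eigenvalue and the band function has a nondegenerate extremum. Then $d_N(E)=\#F_E\cdot h_{n,N}$.*

They verified the last set of hypotheses in several cases at the bottom of the spectrum [KP1, Theorem 28]. They conjectured that, for a generic self-adjoint second order operator, each gap endpoint is a *unique* and nondegenerate extremum of a single band function [KP1, Conjecture 27]. They also expected that finite dimensionality at an interior point of the spectrum can only be an accident.

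The strongest results I know in this direction are the following.

- Klopp and Ralston [KR] proved that gap edges of Schrödinger operators are generically simple.
- Filonov and Kachkovskiy [FK] proved that in dimension two band edges are attained at finitely many points.
- Colin de Verdière [CdV] obtained the Morse property for finitely many bands of small generic potentials in dimension two.
- Tao and Yang [TY, Theorem 1.1] recently proved the next theorem.

**Theorem TY.** *For $V$ in a residual subset of $L^\infty(\mathbb R^n/\mathbb Z^n,\mathbb R)$, $n\ge2$, each endpoint of each gap of $-\Delta+V$ is attained at finitely many quasimomenta. At each of them the eigenvalue is simple and its Hessian is definite.*

Theorem TY does not bound the number of these quasimomenta, so it does not determine $d_N(E)$. It does not treat variable metrics, magnetic fields or interior energies.

### 1.3. New results

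**Time reversal.** Suppose $B\equiv0$. On the universal cover $\widetilde M$ write $A=d\eta$. Multiplication by $e^{i\eta}$ turns $H_V$ into the real operator $d^*d+V$; we call this the *real gauge*. In it, Bloch functions with quasimomentum $k$ transform under $\pi_1(M)$ by a unitary character
$$\chi_k(g)=\chi_0(g)e^{ik\cdot[g]},$$
where $[g]$ is the image of $g$ in $\mathbb Z^n$.

Call the operator *reversible* if $B\equiv0$ and $\overline{\chi_0}=\chi_{k_*}$ for some $k_*$. Then $\overline{\chi_k}=\chi_{\bar k}$ for $\bar k:=k_*-k$, and $\lambda_j(\bar k)=\lambda_j(k)$. For example, $A=0$ gives $\bar k=-k$. If $B\equiv 0$ and the operator is not reversible, then $\overline{\chi_k}\ne\chi_{k'}$ for all $k,k'$.

The *orbit* of $k$ is $\{k,\bar k\}$ in the reversible case and $\{k\}$ otherwise. We call $k$ *fixed* if the operator is reversible and $\bar k=k$ in $\mathbb T^n$.

**Genericity.** Fix a nonempty open set $\omega\subset M$. If $B\not\equiv0$, assume that $B$ does not vanish identically on $\omega$. Fix $W_1,W_2,\ldots\in C^\infty$ whose closed span in $L^2(M)$ contains $C_c^\infty(\omega)$.

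A subset of $C^\infty$ is *negligible* if it is covered by countably many closed sets, each of which, for some $i$, meets every line $V+\mathbb RW_i$ in a Lebesgue null set. "Almost every $V$" means outside a negligible set.

This implies both usual notions of genericity. Let $V_0\in C^\infty$.

- If a Fréchet space $\mathcal V$ embeds continuously in $C^\infty$ and contains all $W_i$, then a negligible set is meagre in $V_0+\mathcal V$. One may take $\mathcal V=C^\infty$, or the smooth functions supported in $\overline\omega$.
- Let $\xi_i$ be independent real random variables with densities, such that $\sum\xi_iW_i$ converges in $C^\infty$ almost surely. By Fubini's theorem, $V_0+\sum\xi_iW_i$ almost surely avoids any given negligible set.

**Theorem 1.** *For almost every $V$ the following holds. At every edge $E$, the set $F_E$ is a single orbit, the eigenvalue $E$ is simple there, and the band function has a nondegenerate extremum there. Moreover, for all $E\in\mathbb R$ and $N\ge0$,*
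$$d_N(E)=\begin{cases}0,&E\notin\sigma(H_V),\\ \#F_E\cdot h_{n,N},&E\text{ an edge},\\ \infty,&E\in\operatorname{int}\sigma(H_V).\end{cases}$$
*Thus $d_N(E)\in\{h_{n,N},2h_{n,N}\}$ at every edge. If the operator is not reversible, in particular if $B\not\equiv0$, then $d_N(E)=h_{n,N}$ at every edge.*

We deduce this from a theorem about the whole dispersion relation. Let $E$ be an eigenvalue of $H_V(k)$, with eigenspace $\mathcal K$ and orthogonal projection $\Pi$ onto $\mathcal K$. Define
$$L_{k,E}:\mathbb R^n\to\operatorname{Herm}(\mathcal K),\qquad v\mapsto\Pi\,(v\cdot\partial_kH_V(k))|_{\mathcal K}.$$
Call $(k,E)$ *critical* if $L_{k,E}$ is not onto. For a simple eigenvalue this means that the gradient of the band function vanishes.

**Theorem 2.** *For almost every $V$:*

*(a) For every $k$ and every eigenvalue $E$ of $H_V(k)$, we have $\operatorname{Ran}L_{k,E}+\mathbb RI=\operatorname{Herm}(\mathcal K)$. If $k$ is fixed, all eigenvalues are simple.*

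*(b) For each $E$, the points $k$ with $(k,E)$ critical form at most one orbit.*

*(c) At every critical point with a simple eigenvalue, the Hessian of the band function is nondegenerate.*

**Corollary 3 (the Kuchment–Pinchover conjecture).** *Consider periodic operators on $\mathbb R^n$, $n\ge2$.*

*(i) For a residual set of smooth self-adjoint second order operators with positive definite principal symbol, every gap endpoint is a unique nondegenerate extremum of a single band function.*

*(ii) Within the class of such operators with real coefficients, the same holds with uniqueness up to $k\mapsto-k$.*

*(iii) The conclusion of (ii) also holds for $-\Delta+V$, with $V$ in a residual subset of $L^\infty(\mathbb R^n/\mathbb Z^n,\mathbb R)$.*

**Corollary 4 (band crossings).** *For almost every $V$, every eigenvalue multiplicity $m$ satisfies $m^2-1\le n$. If $n=2$, every $\lambda_j$ is simple everywhere and is a real analytic Morse function. If $n=3$, every multiple eigenvalue is double and conical:*
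$$\lambda_\pm(k_0+w)=E+a\cdot w\pm|Sw|+O(|w|^2),\qquad a\in\mathbb R^3,\ S\in GL_3(\mathbb R).$$

With "conical" understood in this sense, the last statement gives the density asserted in Drouot's conjecture [D, Conjecture 1]. I do not claim the openness, for all bands at once, that is also conjectured there.

The factor $2$ in Theorem 1 cannot be dropped. In [HKSW, Section 4] there are periodic Laplace–Beltrami operators with gap edges attained only at points that are not fixed, and this property survives small changes of $V$.

Theorem TY is used only for Corollary 3(iii).

**Method.** Sard's theorem is used in the spirit of Uhlenbeck [U], and the first variation in $V$ is read as a density, as in [KR, TY]. A degeneracy that survives perturbation produces a kernel $\gamma(x,y)$, built from solutions, that vanishes on the diagonal. The new step is to differentiate this identity in $V$ again. The derivative is a pseudodifferential operator applied to the perturbation, and Sard's theorem forces it to have finite rank. Its symbol therefore vanishes. This forces $\gamma$, or its real part when $B\equiv0$, to vanish off the diagonal as well.

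We use standard perturbation theory, the classical pseudodifferential calculus, and Aronszajn's unique continuation theorem [A]: a solution of $(H_V-E)u=0$ on a connected open set that vanishes to infinite order at a point is zero.

## 2. Charts and a Sard lemma

Write $D_W$ for the derivative with respect to $V$ in the direction $W$. A function on an open subset of $\mathbb R^l\times C^\infty$ is *regular* if all its iterated derivatives in the first variable, and in fixed directions in the second, exist and are jointly continuous.

Let $E_0$ be an eigenvalue of $H_{V_0}(k_0)$ of multiplicity $m$. For $(k,V)$ near $(k_0,V_0)$, take the Riesz projection of $H_V(k)$ for a small circle about $E_0$. Apply it to a fixed basis of the original eigenspace and orthonormalize. This gives regular $C^\infty(M,\mathbb C)$-valued functions $e_1,\dots,e_m$ of $(k,V)$. Put
$$\Lambda_{ab}=\int_M\overline{e_a}\,H_V(k)e_b\,d\mu,\qquad\Psi_a=e^{ik\cdot\varphi}e_a.$$
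Then
$$H_V\Psi_b=\sum_a\Psi_a\Lambda_{ab}.\tag{1}$$
We call these data a *chart*.

For each $m$, the triples $(k,V,E)$ with multiplicity exactly $m$ form a separable metric space. So we can fix countably many charts such that every such triple has a chart of size $m$ with $\Lambda(k,V)=EI$.

At a point where $\Lambda=EI$, orthonormality gives
$$v\cdot\partial_k\Lambda=L_{k,E}(v),\qquad D_W\Lambda_{ab}=\int_MW\overline{e_a}e_b\,d\mu.\tag{2}$$

The resolvent $R$ satisfies $D_WR=-RWR$, and in the construction above it is applied only to smooth functions. Hence, for every real $s$ and every multi-index $\alpha$,
$$W\mapsto\partial_k^\alpha D_We_a\ \text{ is bounded on }H^s(M),\qquad |\partial_k^\alpha D_W\Lambda|\le C\|W\|_{H^s}.\tag{3}$$

**Lemma 5.** *Let $F_1,F_2,\ldots$ be regular real functions on an open set $\Omega\subset\mathbb R^l\times C^\infty$. For almost every $V$ the following holds. For every $z$ with $(z,V)\in\Omega$ and every $i$, there is $\zeta\in\mathbb R^l$ such that*
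$$D_{W_i}F_a(z,V)=D_zF_a(z,V)\,\zeta\quad\text{for all $a$ with }F_a(z,V)=0.\tag{4}$$

*Proof.* Fix $i$ and a finite list $\mathbf F=(F_{a_1},\dots,F_{a_q})$. Let $Z\subset\Omega$ be defined by
$$\mathbf F=0,\qquad\operatorname{rank}D_z\mathbf F<q,\qquad\operatorname{rank}(D_z\mathbf F,D_{W_i}\mathbf F)=q.$$
The set $Z$ is locally closed. So it is a countable union of closed sets on which $z$ is bounded, and the projections of these sets to $C^\infty$ are closed.

Restrict to a line $V+sW_i$. The points $(z,s)$ where $\mathbf F=0$ and the differential of $\mathbf F$ has rank $q$ form a smooth manifold. The points coming from $Z$ are critical points of the function $s$ on this manifold. By Sard's theorem their $s$-values form a null set. Thus the projection of $Z$ is negligible. Discard these projections for all of the countably many choices of $i$ and $\mathbf F$.

Suppose the linear system (4) is inconsistent. Choose a maximal linearly independent set among its augmented rows $(D_zF_a,D_{W_i}F_a)\in\mathbb R^{l+1}$. This finite subsystem is equivalent to (4), so it is inconsistent, and its coefficient matrix does not have full row rank. Hence $(z,V)$ lies in one of the sets $Z$, and $V$ was discarded. ∎

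## 3. The rigidity statement

A kernel is *Hermitian* if $\gamma(y,x)=\overline{\gamma(x,y)}$. For a chart of size $m$ and $c\in\operatorname{Herm}(m)$, put
$$\gamma_c(x,y)=\sum_{a,b}c_{ab}\Psi_a(x)\overline{\Psi_b(y)}.$$
For a chart of size one write $\lambda=\Lambda$. For $v\in\mathbb R^n$ put $\lambda_t=\lambda(k+tv,V)$, $\Psi_t=\Psi(k+tv,V)$, and
$$\gamma^{(\ell)}(x,y)=\partial_t^\ell\big|_{t=0}\Psi_t(x)\overline{\Psi_t(y)}.$$

We use four types of pairs $(\Phi,\gamma)$. Each consists of a real function and a Hermitian kernel, both regular in $(z,V)$.

| Type | Data | Variable $z$ | $\Phi$ | $\gamma$ |
|---|---|---|---|---|
| I | two charts | $(k_1,k_2,c_1,c_2,E)$ | $\sum_{j=1}^2\operatorname{tr}c_j(\Lambda_j(k_j,V)-E)$ | $\gamma_{c_1}+\gamma_{c_2}$ |
| II | a chart, a fixed point $k$ | $(c,E)$ | $\operatorname{tr}c(\Lambda(k,V)-E)$ | $\gamma_c$ |
| III | a chart of size one | $(k,v)$ | $v\cdot\nabla_k\lambda$ | $\gamma^{(1)}$ |
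| IV | a chart of size one, a fixed point $k$ | $v$ | $\operatorname{Hess}_k\lambda(v,v)$ | $\gamma^{(2)}$ |

There are countably many such pairs. A *stationary zero* is a point $(z,V)$ where $\Phi=0$ and $D_z\Phi=0$.

**Proposition 6.** *For almost every $V$, at every stationary zero $(z,V)$ of each of these pairs:*

- *if $B\not\equiv0$, then $\gamma=0$ on $X\times X$;*
- *if $B\equiv0$, then $\operatorname{Re}\gamma=0$ on $\widetilde M\times\widetilde M$ in the real gauge.*

We first record the properties of a stationary zero that the proof uses. Put $T=H_V-E$, where $E=\lambda(k,V)$ in types III and IV. The sign $\equiv$ between expressions linear in $W$ means equality modulo a smoothing operator applied to $W$.

In every type,
$$\gamma(x,y)=\sum_{a,b} C_{ab}u_a(x)\overline{u_b(y)},$$
with a Hermitian matrix $C$ independent of $V$. In types I and II the $u_a$ are the functions $\Psi_a$. In types III and IV they are $\partial_t^a\Psi_t|_{t=0}$ for $0\le a\le\ell$, where $\ell=1$ and $\ell=2$ respectively. We claim that at a stationary zero
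$$D_W\Phi=\int_MW(x)\gamma(x,x)\,d\mu,\qquad Tu_a=0,\qquad TD_Wu_a\equiv-Wu_a.\tag{5}$$

In types I and II, stationarity in the matrix variables gives $\Lambda=EI$ in each chart. Then (5) follows from (1), its derivative in $V$, (2) and (3).

In type III we have $\partial_t\lambda_t|_{t=0}=\Phi=0$. In type IV, $\lambda_t$ is even in $t$ and $\partial_t^2\lambda_t|_{t=0}=\Phi=0$. In both cases (5) follows, using (3), by differentiating up to $\ell$ times in $t$ the identities
$$D_W\lambda_t=\int_M W|\Psi_t|^2d\mu,\qquad(H_V-\lambda_t)\Psi_t=0,$$
$$(H_V-\lambda_t)D_W\Psi_t=-W\Psi_t+(D_W\lambda_t)\Psi_t.$$

## 4. Proof of Proposition 6

Fix a small coordinate ball $U\subset\omega$ and identify it with one of its lifts. If $B\not\equiv0$, choose $U$ so that $B$ vanishes nowhere on it. If $B\equiv0$, work in the real gauge. We identify vectors and covectors using the metric.

### 4.1. Finite rank

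For a Hermitian kernel $\kappa$ on $U\times U$, define
$$\rho[\kappa](x)=\kappa(x,x),\qquad J[\kappa](x)=\operatorname{Im}d_x\kappa(x,y)\big|_{y=x},\qquad\beta[\kappa]=B(\,\cdot\,,J[\kappa]).$$

For each pair $(\Phi,\gamma)$, apply Lemma 5 to the following functions: $\Phi$, and all components of $\rho[\gamma]$, $J[\gamma]$, $\beta[\gamma]$ at a countable dense set of points of $U$. Discard the resulting negligible sets. Let $(z,V)$ be a stationary zero with $V$ not discarded.

Since $D_z\Phi=0$, (4) gives $D_{W_i}\Phi=0$ for all $i$. By (5) and the choice of the $W_i$,
$$\rho[\gamma]=0\quad\text{on }U.\tag{6}$$

We also obtain the following principle.

**(FR)** *Let $\mathcal I$ be one of $\rho,J,\beta$. If $\mathcal I[\gamma]=0$ on $U$, then the map $W\mapsto\mathcal I[D_W\gamma]$ has finite rank on $C_c^\infty(U,\mathbb R)$.*

Indeed, by (4), each $\mathcal I[D_{W_i}\gamma]$ lies in the span of the finitely many $\mathcal I[\partial_{z_j}\gamma]$. By (3), the map $W\mapsto\mathcal I[D_W\gamma]$ is continuous from $L^2(M)$ to distributions on $U$. A finite dimensional subspace is closed, so the same inclusion holds for all $W$ in the closed span of the $W_i$.

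Let $G$ be a properly supported parametrix of $T$ on $U$. For a Hermitian kernel $\kappa$ define
$$K_W(\cdot,y)=G\big(W\kappa(\cdot,y)\big),$$
$$S_0^\kappa W(x)=K_W(x,x),\qquad S_1^\kappa W(x)=(d_x-d_y)K_W(x,y)\big|_{y=x}.$$
Both $S_0^\kappa$ and $S_1^\kappa$ are classical pseudodifferential operators.

By (3) and (5), $D_Wu_a\equiv GTD_Wu_a\equiv-G(Wu_a)$. Taking $\kappa=\gamma$, we get for real $W$
$$D_W\gamma(x,y)\equiv-K_W(x,y)-\overline{K_W(y,x)}.$$
Therefore
$$\rho[D_W\gamma]\equiv-2\operatorname{Re}S_0^\gamma W,\qquad J[D_W\gamma]\equiv-\operatorname{Im}S_1^\gamma W.\tag{7}$$

If $S$ has symbol $s$, the complex linear extensions of $W\mapsto\operatorname{Re}SW$ and $W\mapsto\operatorname{Im}SW$ have symbols
$$\tfrac12\big(s(x,\xi)+\overline{s(x,-\xi)}\big),\qquad\tfrac1{2i}\big(s(x,\xi)-\overline{s(x,-\xi)}\big).\tag{8}$$

Finally, *all homogeneous terms in the symbol of a classical operator $S$ of finite rank vanish.* Otherwise let $\nu$ be the degree of the first nonzero term. For a suitable cutoff $f$ and covector $\xi$, the functions $\tau^{-\nu}fS(fe^{i\tau\xi\cdot x})$ tend to zero weakly but not strongly in $L^2$ as $\tau\to\infty$. This is impossible in a finite dimensional space.

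### 4.2. Principal symbols

Say that $\kappa$ *vanishes to order $r$* if $\partial_x^\alpha\kappa(y,y)=0$ for all $|\alpha|<r$ and all $y\in U$. Let $p_y(x-y)$ then be the Taylor term of degree $r$ of $\kappa(\cdot,y)$ at $y$.

Differentiating along the diagonal shows that, in derivatives of total order at most $r$ evaluated on the diagonal, $\partial_y$ may be replaced by $-\partial_x$. For Hermitian $\kappa$ this gives $\overline{p_y}=(-1)^rp_y$. Hence
$$q_y:=(-i)^rp_y$$
is a real polynomial. It also follows that a *real symmetric* kernel vanishing to an odd order $r$ vanishes to order $r+1$.

**Lemma 7.** *Let $\kappa$ be Hermitian, satisfy $T\kappa(\cdot,y)=0$ for all $y$, and vanish to order $r\ge1$. Fix $y$, and change coordinates linearly so that the metric is Euclidean at $y$. Put $q=q_y$ and $a_r=(-2)^rr!$. Then $S_0^\kappa$ and $S_1^\kappa$ have orders at most $-2-r$ and $-1-r$, and their symbols of these degrees at $y$ are*
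$$s_0=a_r\frac{q(\xi)}{|\xi|^{2r+2}},\qquad s_1=\frac{2i\,a_{r-1}}{|\xi|^{2r}}\Big(\nabla q(\xi)-r\,q(\xi)\frac{\xi}{|\xi|^2}\Big).\tag{9}$$
*For even $r$, the corresponding symbol of $\operatorname{Re}S_0^\kappa$ is $s_0$. For odd $r$, that of $\operatorname{Im}S_1^\kappa$ is $s_1/i$. In either case this symbol is nonzero if $q\ne0$.*

*Proof.* The lowest Taylor term of the equation $T\kappa(\cdot,y)=0$ shows that $q$ is harmonic. For a homogeneous harmonic polynomial of degree $r$, Hobson's formula gives
$$q(\partial_\xi)|\xi|^{-2}=a_r\,q(\xi)|\xi|^{-2r-2}.\tag{10}$$
This is immediate for $q=(w\cdot\xi)^r$ with $w$ complex and $w\cdot w=0$, and such polynomials span the harmonic ones.

Let $b(x,\xi)=|\xi|_x^{-2}+\cdots$ be the symbol of $G$. The operator $W\mapsto K_W(\cdot,y)$ has symbol
$$e(x,y,\xi)\sim\sum_\alpha\frac1{\alpha!}\,\partial_\xi^\alpha b(x,\xi)\,(-i\partial_x)^\alpha\kappa(x,y).\tag{11}$$
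On the diagonal only terms with $|\alpha|\ge r$ remain. Hence $s_0=q(\partial_\xi)|\xi|^{-2}$.

The symbol of $S_1^\kappa$ is $i\xi e+(d_x-d_y)e$, restricted to the diagonal. In the second summand the leading terms have $|\alpha|=r-1$, with the extra derivative falling on $\kappa$. There $d_x-d_y$ acts as $2d_x$. So
$$s_1=i\xi\,q(\partial_\xi)|\xi|^{-2}+2i\,(\nabla q)(\partial_\xi)|\xi|^{-2}.$$
Apply (10) to $q$ and to its first derivatives, and use $a_r=-2ra_{r-1}$. This gives (9).

For even $r$, the function $s_0$ is real and even. For odd $r$, the function $s_1/i$ is real and even. So (8) identifies the symbols as claimed. Clearly $s_0\neq0$ if $q\neq0$. Finally,
$$s_1=2ia_{r-1}|\xi|^{-r}\nabla\big(q/|\xi|^r\big).$$
If this vanishes identically, then $q$ is constant on the unit sphere, which is connected because $\dim M\ge2$. For odd $r$ this forces $q=0$. ∎

If a kernel as in Lemma 7 is not identically zero, unique continuation shows that there is a largest $r$ to which it vanishes. We call this its *exact order*. For this $r$ we have $q_y\ne0$ for some $y$.

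### 4.3. The case $B\equiv0$

Here $T$ is real, and we choose $G$ real. The kernel $\Gamma=\operatorname{Re}\gamma$ is real and symmetric, solves $T\Gamma(\cdot,y)=0$, and vanishes on the diagonal by (6). Also $\operatorname{Re}S_0^\gamma=S_0^\Gamma$.

If $\Gamma\ne0$ on $U\times U$, its exact order is even. By Lemma 7, $S_0^\Gamma$ then has a nonzero principal symbol. This contradicts (7) and (FR) for $\rho$. So $\Gamma=0$ on $U\times U$. Unique continuation in each variable gives $\Gamma=0$ on $\widetilde M\times\widetilde M$.

### 4.4. The case $B\not\equiv0$

Write $J=J[\gamma]$.

**Step 1: $\beta[\gamma]=0$ on $U$.** Let $\theta(x,y)$ be the integral of $A$ along the coordinate segment from $y$ to $x$. Put
$$\gamma_y(x)=e^{i\theta(x,y)}\gamma(x,y),\qquad\Gamma(x,y)=\operatorname{Re}\gamma_y(x).$$
Since $\theta$ is antisymmetric, $\Gamma$ is real and symmetric. It vanishes on the diagonal, so it vanishes to order $2$.

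Fix $y$. The function $\gamma_y$ is annihilated by
$$T_y=e^{i\theta(\cdot,y)}Te^{-i\theta(\cdot,y)}=T^0-2i\langle A_y,d\,\cdot\,\rangle-i\operatorname{div}_\mu A_y+|A_y|^2,$$
where $T^0=d^*d+V-E$ is real and
$$A_y=A-d_x\theta=\tfrac12B|_y(x-y,\cdot)+O(|x-y|^2).$$
Both $A_y$ and $\operatorname{div}_\mu A_y$ vanish at $y$, the latter because $B$ is antisymmetric. Also $\gamma_y(y)=0$ and $\operatorname{Im}d\gamma_y(y)=J(y)$. The real part of the equation $T_y\gamma_y=0$ is therefore
$$\big(T^0\Gamma(\cdot,y)\big)(x)=-B|_y\big(x-y,J(y)\big)+O(|x-y|^2).\tag{12}$$
Setting $x=y$ shows that the quadratic Taylor term $p$ of $\Gamma(\cdot,y)$ is harmonic, in linear coordinates making the metric Euclidean at $y$.

We now compute the term of degree $-4$ in the symbol of $\operatorname{Re}S_0^\gamma$ at $y$. The symbol of an operator $S$ at $y$ depends only on the functional $W\mapsto SW(y)$. Since $\theta(y,y)=0$,
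$$S_0^\gamma W(y)=G_y(W\gamma_y)(y),$$
where $G_y=e^{i\theta(\cdot,y)}Ge^{-i\theta(\cdot,y)}$ is a parametrix of $T_y$.

Let $G^0$ be a real parametrix of $T^0$. The operators $T_y$ and $T^0$ have the same principal symbol, and their first order coefficients agree at $y$. Hence the symbols of $G_y$ and $G^0$ agree at $y$ in degrees $-2$ and $-3$. Since $\gamma_y(y)=0$, the term $\alpha=0$ in the composition formula (11) is absent. So replacing $G_y$ by $G^0$ changes the symbol of $W\mapsto G_y(W\gamma_y)$ at $y$ only in degrees at most $-5$.

Thus, modulo such degrees, the symbol of $\operatorname{Re}S_0^\gamma$ at $y$ is that of $W\mapsto G^0(W\Gamma(\cdot,y))$. By (10) and (11), its term of degree $-4$ is
$$-p(\partial_\xi)|\xi|^{-2}=-8\,p(\xi)|\xi|^{-6}.$$
This vanishes by (6), (7) and (FR). Hence $p=0$.

As $y$ was arbitrary, $\Gamma$ vanishes to order $3$. Being real and symmetric, it vanishes to order $4$. The left side of (12) is then $O(|x-y|^2)$, so $B(\cdot,J)=0$ on $U$.

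**Step 2: $J=0$ on $U$.** By Step 1, (FR) applies to $\beta$. Use (7) and Lemma 7 with $r=1$, for which $q(\xi)=\langle J,\xi\rangle$. The vanishing of the symbol of degree $-2$ of $W\mapsto\beta[D_W\gamma]$ gives
$$B\Big(\cdot\,,\,J-\langle J,\xi\rangle\frac{\xi}{|\xi|^2}\Big)=0.$$
By Step 1, $\langle J,\xi\rangle B(\cdot,\xi)=0$ for all $\xi$. A product of two nonzero linear forms is nonzero, and $B$ vanishes nowhere on $U$. Hence $J=0$.

**Step 3: $\gamma=0$.** Now (FR) applies to both $\rho$ and $J$. By (7), the symbols of $\operatorname{Re}S_0^\gamma$ and $\operatorname{Im}S_1^\gamma$ vanish in every degree. If $\gamma\ne0$ on $U\times U$, Lemma 7 with $r$ the exact order contradicts this, whichever parity $r$ has. So $\gamma=0$ on $U\times U$, and on $X\times X$ by unique continuation.

This completes the proof of Proposition 6. ∎

## 5. Proof of Theorem 2

Let $V$ satisfy Proposition 6. If $B\equiv0$, we work on $\widetilde M$ in the real gauge. If $B\not\equiv0$, we work on $X$, with $\chi_k(g)=e^{ik\cdot g}$ and $[g]=g$. Recall that nonzero functions transforming by distinct characters are linearly independent.

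**Simplicity at fixed points.** Let $k$ be fixed. Then $\chi_k$ is real, so each eigenspace is invariant under complex conjugation. A multiple eigenvalue $E$ would have two real orthonormal eigenfunctions $f_1,f_2$. Choose $c$ with
$$\gamma_c(x,y)=f_1(x)f_1(y)-f_2(x)f_2(y).$$
Then $\operatorname{tr}c=0$, so $(c,E)$ gives a stationary zero of type II. But $\operatorname{Re}\gamma_c\ne0$, contradicting Proposition 6.

**Parts (a) and (b).** Let $E$ be an eigenvalue at $k_1$ and at $k_2$. Let $c_j$ be Hermitian and orthogonal to $\operatorname{Ran}L_{k_j,E}$ for the trace pairing. Suppose that
$$\operatorname{tr}c_1+\operatorname{tr}c_2=0,$$
and that either $c_2=0$ or $k_1,k_2$ lie in different orbits. We claim that $c_1=0$.

By (2), these data give a stationary zero of type I. As a function of $x$, the kernel $\gamma_{c_j}(x,y)$ transforms by $\chi_{k_j}$.

- If $B\not\equiv0$, then $\gamma_{c_1}+\gamma_{c_2}=0$. Hence $\gamma_{c_1}=0$.
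- If $B\equiv0$, then $\gamma_{c_1}+\overline{\gamma_{c_1}}+\gamma_{c_2}+\overline{\gamma_{c_2}}=0$. Separating characters gives $\gamma_{c_1}+\overline{\gamma_{c_1}}=0$. If $k_1$ is not fixed, then $\chi_{k_1}\ne\overline{\chi_{k_1}}$, so $\gamma_{c_1}=0$. If $k_1$ is fixed, the eigenvalue is simple, and restriction to the diagonal gives $c_1|\Psi|^2=0$.

Since the $\Psi_a$ are linearly independent, $c_1=0$ in all cases.

Taking $k_2=k_1$ and $c_2=0$ shows that no nonzero Hermitian matrix is orthogonal to $\operatorname{Ran}L_{k_1,E}+\mathbb RI$. This proves (a).

Suppose $(k_1,E)$ and $(k_2,E)$ are critical, with $k_1,k_2$ in different orbits. Choose $c_j\ne0$ orthogonal to $\operatorname{Ran}L_{k_j,E}$. By (a), $\operatorname{tr}c_j\ne0$, so we can rescale to get $\operatorname{tr}c_1=1=-\operatorname{tr}c_2$. This contradicts the claim and proves (b).

**Part (c).** Suppose $\nabla\lambda(k)=0$ and $\operatorname{Hess}\lambda(k)v=0$. We must show that $v=0$. Differentiating $\Psi_t(gx)=\chi_k(g)e^{itv\cdot[g]}\Psi_t(x)$ in $t$ gives
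$$\gamma^{(1)}(gx,y)=\chi_k(g)\big(\gamma^{(1)}+i(v\cdot[g])\gamma^{(0)}\big)(x,y),\tag{13}$$
$$\gamma^{(2)}(gx,y)=\chi_k(g)\big(\gamma^{(2)}+2i(v\cdot[g])\gamma^{(1)}-(v\cdot[g])^2\gamma^{(0)}\big)(x,y).\tag{14}$$

Suppose first that $k$ is not fixed. The point $(k,v)$ gives a stationary zero of type III. If $B\not\equiv0$, then $\gamma^{(1)}=0$.

If $B\equiv0$, then $\gamma^{(1)}=-\overline{\gamma^{(1)}}$. Choose $g$ with $\chi_k(g)\notin\mathbb R$, and let $\tau_g$ be translation by $g$ in $x$. By (13), $\gamma^{(1)}$ is annihilated by $(\tau_g-\chi_k(g))^2$. By conjugation it is also annihilated by $(\tau_g-\overline{\chi_k(g)})^2$. These two polynomials in $\tau_g$ are coprime, so again $\gamma^{(1)}=0$.

In both cases (13) gives $(v\cdot[g])\gamma^{(0)}=0$ for all $g$. Hence $v=0$.

Suppose now that $k$ is fixed. Then $v$ gives a stationary zero of type IV, so $\operatorname{Re}\gamma^{(2)}=0$. Put $y=x$ in (14) and take real parts. Since $\chi_k(g)=\pm1$ and $\gamma^{(1)}(x,x)$ is real, we get $(v\cdot[g])^2|\Psi(x)|^2=0$ for all $g$ and $x$. Hence $v=0$. ∎

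## 6. Proof of Theorem 1

Let $V$ satisfy Theorem 2. Suppose that $E$ is an edge, or that $F_E$ is finite and nonempty. We show that $E$ is an edge with the stated properties. It follows that $F_E$ is infinite at every interior point of the spectrum, and Theorem KP then gives the formula for $d_N(E)$.

**Step 1: separation of the bands.** Put $\lambda_0=-\infty$. There is $j\ge0$ such that
$$\lambda_j(k)\le E\le\lambda_{j+1}(k)\quad\text{for all }k\in\mathbb T^n.\tag{15}$$
If $E$ is an edge, it is an endpoint of an interval free of spectrum, because the bands form a locally finite family of closed intervals. The number of eigenvalues below that interval is independent of $k$, and (15) follows.

If $F_E$ is finite, then $\mathbb T^n\setminus F_E$ is connected and dense, since $n\ge2$. The number of eigenvalues below $E$ is constant on it, and (15) follows by continuity.

**Step 2: $F_E$ is one orbit.** Let $k\in F_E$. If $(k,E)$ were not critical, there would be $v$ with $L_{k,E}(v)=I$. Then $\Lambda(k+tv)=(E+t)I+O(t^2)$, so some band function would take values on both sides of $E$. This contradicts (15). By Theorem 2(b), $F_E$ is a single orbit. In particular it is finite.

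**Step 3: the two bands in (15) do not touch.** Suppose $\lambda_j(k_0)=\lambda_{j+1}(k_0)=E$, with multiplicity $m\ge2$. By Theorem 2(a), the traceless part $\Lambda^\circ(k)$ of $\Lambda(k)$ is a submersion at $k_0$ onto the traceless Hermitian matrices.

Let $\lambda_j,\lambda_{j+1}$ be the eigenvalues of $\Lambda$ in positions $i,i+1$. If the eigenvalues of $\Lambda^\circ(k)$ in these positions coincide, then $k\in F_E$ by (15). For $k$ near $k_0$ this forces $k=k_0$.

If $m\ge3$, there are arbitrarily small nonzero traceless matrices with this coincidence. They are values of $\Lambda^\circ$ at points $k\ne k_0$ close to $k_0$, a contradiction. So $m=2$. The fibre $\{\Lambda^\circ=0\}$ has dimension $n-3$, and $k_0$ is isolated in it. Hence $n=3$, and $\Lambda^\circ$ is a local diffeomorphism.

We exclude this last case by the Nielsen–Ninomiya argument [NN]. The Bloch eigenfunctions of the first $j$ bands span a complex vector bundle $\mathcal E$ over $\mathbb T^3\setminus F_E$. On a small sphere about $k_0$ it is the sum of two bundles:

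- the bundle of the first $j-1$ bands, which extends over the ball and is therefore trivial;
- the pullback under $\Lambda^\circ$ of the lower eigenline bundle over the nonzero traceless Hermitian $2\times2$ matrices, which is the Hopf bundle.

So the first Chern number of $\mathcal E$ on this sphere is $\pm1$. By Stokes' theorem, the Chern numbers on the outward oriented spheres about all points of $F_E$ sum to zero. Thus $F_E$ is not a single point. The operator is therefore reversible, and $F_E=\{k_0,\bar k_0\}$ with $\bar k_0\ne k_0$.

The map $k\mapsto k_*-k$ carries the first sphere to the second and reverses orientation. It also pulls $\mathcal E$ back to its complex conjugate, whose first Chern class is $-c_1(\mathcal E)$. The two signs cancel, so the two Chern numbers are equal. Their sum is $\pm2$, a contradiction.

**Step 4: conclusion.** Let $k_0\in F_E$. By Step 3 and (15), the bands through $(k_0,E)$ all lie on one side of $E$. So $\Lambda(k)-E$ is semidefinite of a fixed sign near $k_0$, and it vanishes at $k_0$. Hence $L_{k_0,E}=0$. Theorem 2(a) now gives $m=1$, and Theorem 2(c) shows that the extremum is nondegenerate.

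The spectra at the points of an orbit coincide, so exactly one band function attains $E$. By (15) and compactness, an open interval on the other side of $E$ is free of spectrum. Thus $E$ is an edge. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 3.** We apply Theorems 1 and 2 with $\omega=M=\mathbb R^n/\mathbb Z^n$. In (i) we first discard the closed nowhere dense set of operators with $B\equiv0$.

In each of the three classes, let $O_j$ be the open set where $\max\lambda_j<\min\lambda_{j+1}$. Let $O_j'\subset O_j$ consist of the operators for which each end of this gap is simple, nondegenerate and attained on a single orbit.

The set $O_j'$ is open. Indeed, after a small perturbation all extremal points remain near the old ones. By the implicit function theorem there is exactly one critical point near each old one. In the real classes, symmetry under $k\mapsto-k$ shows that these points again form one orbit.

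It remains to show that $O_j'$ is dense in $O_j$, since $\bigcup_j(O_j\setminus O_j')$ is then meagre. In (i) and (ii) this follows from Theorem 1, by varying only $V$.

For (iii), take $V\in O_j$ satisfying Theorem TY; such $V$ are dense in $O_j$. Let $k_1,\dots,k_q$ be the points where one end of the gap is attained. Fix a finite $p>n$. Multiplication by an $L^p$ function is a relatively compact perturbation of $-\Delta$ on the torus, with $H^2\to L^2$ norm controlled by the $L^p$ norm.

By analytic perturbation theory and the implicit function theorem, the $k_a$ continue to critical points $k_a(V')$ with critical values $E_a(V')$. These are real analytic for $V'$ in a small $L^p$ ball about $V$. Shrink the ball so that points in different orbits remain in different orbits.

Smooth functions are dense in $L^p$, so the ball contains a smooth $V_1$ satisfying Theorem 2. By Theorem 2(b), $E_a(V_1)\ne E_b(V_1)$ whenever $k_a,k_b$ are in different orbits. Put $V_s=V+s(V_1-V)$. The functions $E_a(V_s)-E_b(V_s)$ are analytic on $[0,1]$ and nonzero at $s=1$. So they are nonzero for all small $s>0$.

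For such $s$, the gap end is attained only among the points $k_a(V_s)$, and hence on one orbit. It remains simple and nondegenerate. The same $V_1$ can be chosen for both ends of the gap. Since $V_s\to V$ in $L^\infty$, density follows. ∎

**Proof of Corollary 4.** By Theorem 2(a), $\Lambda^\circ$ is a submersion onto a space of dimension $m^2-1$. Hence $m^2-1\le n$.

For $n=2$ this gives $m=1$. The band functions are then real analytic, and they are Morse by Theorem 2(c).

For $n=3$ it gives $m\le2$. If $m=2$, write $\Lambda(k)=b_0(k)I+\sum_{i=1}^3b_i(k)\sigma_i$ in terms of the Pauli matrices. The eigenvalues are $b_0\pm|b|$, where $b=(b_1,b_2,b_3)$. We have $b(k_0)=0$, and $S=Db(k_0)$ is invertible. Taylor expansion gives the stated formula. ∎
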